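# Treewidth determines the cost of convexifying bilinear functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The graph of a bilinear function whose $n$ variables interact along a graph of treewidth $k$ can be convexified by a linear program of size $O(2^k n)$. We prove that this is nearly optimal on every graph, even for semidefinite programs. Every graph of treewidth $k$ supports a bilinear function with coefficients $0,\pm1$ whose convex hull needs size $2^{k/\operatorname{polylog}k}$. This proves a conjecture of Aboulker, Fiorini, Huynh, Macchia and Seif up to a polylogarithmic factor in the exponent. For bounded-degree expanders we prove the conjecture without loss. This gives explicit 0/1 polytopes whose semidefinite extension complexity is exponential in their dimension.

## 1. Introduction

A *bilinear function on* a graph $G=(V,E)$ is a function $f(x)=\sum_{uv\in E}a_{uv}x_ux_v$, where zero coefficients are allowed. Put $n=|V|$ and

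$$X(f)=\operatorname{conv}\{(x,f(x)):x\in[0,1]^V\},\qquad QP(G)=\operatorname{conv}\{(x,(x_ux_v)_{uv\in E}):x\in\{0,1\}^V\}.$$

Binary points suffice in the definition of $X(f)$. Hence $X(f)$ is a linear image of the Boolean quadric polytope $QP(G)$.

For a polytope $P$, let $\operatorname{xc}(P)$ be the least number of inequalities in a linear extended formulation of $P$. Let $\operatorname{xc_{psd}}(P)\le \operatorname{xc}(P)$ be the least $r$ such that $P$ is an affine image of an affine section of the cone of $r\times r$ positive semidefinite (psd) matrices. Neither quantity increases on taking faces or affine images. In particular, both are minor-monotone for $QP(G)$ [1].

Gupte, Kalinowski, Rigterink and Waterer [13] proposed to identify the graphs on which bilinear functions have small extended formulations. They stressed that $X(f)$ may be much simpler than $QP(G)$. They treated cycles, cacti and unit-weight near-cliques, and further families appear in [15]. We answer the question for all graphs and worst-case coefficients, up to a polylogarithmic factor in the exponent.

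### Previous results

Let $k$ be the treewidth of $G$.

* The upper bound $\operatorname{xc}(QP(G))=O(2^kn)$ is standard; see [3]. Fiorini et al. [9] proved $\operatorname{xc}(QP(K_n))=2^{\Omega(n)}$.
* Aboulker et al. [1] conjectured that $\operatorname{xc}(QP(G))=2^{\Omega(k+\log n)}$ for all $G$, and proved this for proper minor-closed classes. The $\log n$ term follows from the dimension.
* For general graphs, the best bound we know of is $2^{\Omega(g)}$, where $g$ is the side of the largest grid minor [1]. The exponent is $k^{1/9}/\operatorname{polylog}k$ by [8], or $k^{1/6}/\operatorname{polylog}k$ by the recent preprint [14]. Grid minors cannot give more than $\sqrt k$ in general.
* Göös, Jain and Watson [10] constructed $n$-dimensional stable set polytopes with $\operatorname{xc}\ge 2^{\Omega(n/\log n)}$. Counting gives 0/1 polytopes with complexity exponential in the dimension [4, 25]. Finding explicit ones is listed as an open problem in [1].
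* For semidefinite programs, Lee, Raghavendra and Steurer [21] proved $\operatorname{xc_{psd}}(QP(K_n))\ge2^{n^{\Omega(1)}}$. In 2026, a bound of $2^{\Omega(n)}$ was obtained for the perfect matching polytope of $K_n$ [23], which has dimension $\Theta(n^2)$. Kothari and Lin [20] obtained $2^{\Omega(n/\log^2n)}$ for approximating constraint satisfaction problems.

### New results

In Theorems 1 and 2, $C$ and $k_0$ are absolute constants.

**Theorem 1.** *For every graph $G$ of treewidth $k\ge k_0$ there is a bilinear function $f$ on $G$, with coefficients in $\{0,\pm1\}$, such that*
$$2^{k/\log^Ck}\le \operatorname{xc_{psd}}(X(f))\le \operatorname{xc_{psd}}(QP(G))\le\operatorname{xc}(QP(G))=O(2^kn).$$

Thus treewidth $O(\log n)$ is sufficient for all bilinear functions on $G$ to have polynomial-size formulations, and treewidth $O(\log n\,(\log\log n)^C)$ is necessary. The necessity holds even if each function may have its own semidefinite formulation.

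Theorem 1 rests on the next two results.

**Theorem 2.** *Let $G$ have treewidth $k\ge k_0$. Let $S\subseteq\{0,1\}^m$ be accepted by a Boolean circuit of fan-in two with at most $k/\log^Ck$ inputs and gates. Then $\operatorname{conv}S$ is a coordinate projection of a face of $X(f)$, for some bilinear $f$ on $G$ with coefficients in $\{0,\pm1\}$.*

**Theorem 3.** *For every $\gamma\in(0,1)$ there is $c>0$ such that every graph $G$ of sufficiently large treewidth $k\ge\gamma|E(G)|$ satisfies $\operatorname{xc_{psd}}(QP(G))\ge 2^{ck}$.*

Theorem 3 proves the conjecture of [1] for every family of bounded-degree expanders. For explicit cubic expanders, $QP(G)$ is an explicit 0/1 polytope of dimension $5n/2$ with linear and semidefinite extension complexity $2^{\Theta(n)}$.

The method also removes the logarithms from the theorem of Kothari and Lin, giving the optimal order of the exponent.

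**Theorem 4.** *Let $P$ be a Boolean predicate whose satisfying assignments have density $\rho$ and support a pairwise uniform distribution. Fix $\rho<s<c<1$. Consider a semidefinite relaxation of Max-$P$ on $n$ variables, in the sense of [21]. If it has value at most $c$ on all instances of optimum at most $s$, then it has size $2^{\Omega(n)}$.*

We do not remove the polylogarithmic factor in Theorem 1. The exact conjecture of [1] remains open for general graphs.

**Conventions.** We write $\partial A$ for the set of edges leaving a vertex set $A$. A graph has *expansion* at least $\phi$ if $|\partial A|\ge\phi|A|$ whenever $A$ contains at most half of the vertices. Given a degree bound $D$, the *lazy walk* takes each incident edge with probability $1/(2D)$ and otherwise stays put. Its transition matrix is symmetric and psd. By Cheeger's inequality, its spectral gap is $\Omega(\phi^2/D^2)$.

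## 2. Semidefinite lower bounds from random restrictions

We use the factorization theorem [9, 11]. Suppose $\operatorname{xc_{psd}}(P)<r$. Then for any points $v_x\in P$ and affine functions $s_Y\ge0$ on $P$, there are psd $r\times r$ matrices with $s_Y(v_x)=\operatorname{tr}(A(x)B_Y)$.

Testing such a factorization against pseudo-expectations on random sets of variables is the strategy of [21], also followed in [20]. We carry it out with the following lemma. (We have not compared this lemma with the method of [23].)

Write $z_S=\prod_{i\in S}z_i$, and let $\|\cdot\|$ be the Frobenius norm. Fix a finite set $U$ and $0<\theta<1$. Let $x\in\{\pm1\}^U$ be uniform. Let $Y\subseteq U$ contain each element independently with probability $\theta$.

**Lemma 5.** *Let $A(x)$ be psd for every $x$. There are psd block matrices $Q^Y=(Q^Y_{S,T})_{S,T\subseteq Y}$ such that, for all $Y$ and $z\in\{\pm1\}^Y$,*
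$$\mathbb E_x[A(x)\mid x_Y=z]=\sum_{S,T\subseteq Y}\theta^{(|S|+|T|)/4}z_Sz_T\,Q^Y_{S,T},$$
*and $\mathbb E_Y\|Q^Y\|^2\le\mathbb E_x\|A(x)\|^2$.*

*Proof.* First let $|U|=1$. Write $\sqrt{A(\pm1)}=R\pm D$. Then $A(\pm1)=A_0\pm A_1$, where $A_0=R^2+D^2$ and $A_1=RD+DR$. Put
$$Q^\emptyset=A_0,\qquad Q^U=\begin{pmatrix}R&\theta^{-1/4}D\end{pmatrix}^{\!\top}\begin{pmatrix}R&\theta^{-1/4}D\end{pmatrix}.$$
These matrices satisfy the identity. Since $R+D$ and $D(R-D)D$ are psd,
$$0\le\operatorname{tr}\big((R+D)D(R-D)D\big)=\operatorname{tr}(RDRD)-\operatorname{tr}D^4 .$$
Hence $\|A_1\|^2=2\operatorname{tr}(R^2D^2)+2\operatorname{tr}(RDRD)\ge2\operatorname{tr}(R^2D^2)+\operatorname{tr}D^4$. It follows that
$$\|Q^U\|^2=\operatorname{tr}\big((R^2+\theta^{-1/2}D^2)^2\big)\le\|A_0\|^2+\theta^{-1}\|A_1\|^2 .$$
Therefore $\mathbb E\|Q^Y\|^2\le\|A_0\|^2+\|A_1\|^2=\mathbb E\|A\|^2$.

In general, pick $u\in U$. For each outcome of $Y\cap\{u\}$, apply the one-variable construction to $x_u$ with the other variables fixed. The result is a psd-valued function of the other variables, to which we apply induction. The identities compose, and so do the inequalities. ∎

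Call a function $s:\{\pm1\}^Y\to\mathbb R$ *$d$-hard* if there is a linear functional $\tilde{\mathbb E}$ on functions of $z\in\{\pm1\}^Y$ such that
$$|\tilde{\mathbb E}z_S|\le1\ \text{ for all }S,\qquad \tilde{\mathbb E}p^2\ge0\ \text{ whenever }\deg p\le d,\qquad \tilde{\mathbb E}s\le-1 .$$

**Proposition 6.** *Let $s_Y:\{\pm1\}^Y\to[0,K]$ satisfy $s_Y(x_Y)=\operatorname{tr}(A(x)B_Y)$ for all $x$ and $Y$, with psd $r\times r$ matrices. Suppose that, with probability at least $1/2$, we have $|Y|\le m$ and $s_Y$ is $d$-hard. Then*
$$r\ge \frac{\theta^{-d/4}}{15K\,4^m}.$$

*Proof.* Restrict to the range of $\mathbb E B_Y$ and change basis so that $\mathbb EB_Y=I$. Then $\|A(x)\|\le\operatorname{tr}A(x)=\mathbb E_Ys_Y(x_Y)\le K$.

By Lemma 5 and Markov's inequality, $\Pr[\|Q^Y\|>3K]\le1/9$ and $\Pr[\operatorname{tr}B_Y>5r]\le1/5$. Fix a $Y$ that avoids both events, has $|Y|\le m$, and for which $s_Y$ is $d$-hard.

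The matrix $q_{S,T}=\operatorname{tr}(Q^Y_{S,T}B_Y)$ is psd, and its entries have absolute value at most $15Kr$. Moreover,
$$s_Y(z)=\sum_{S,T}\theta^{(|S|+|T|)/4}q_{S,T}\,z_Sz_T .$$
The terms with $|S|,|T|\le d$ form a sum of squares of polynomials of degree at most $d$. There are at most $4^m$ other terms. Hence $-1\ge\tilde{\mathbb E}s_Y\ge-4^m\theta^{d/4}\cdot15Kr$. ∎

**Proof of Theorem 4.** By [2, Corollary 1.3] there is $\delta>0$ with the following property. For all large $m$ there are an $m$-variable instance $I$ of optimum at most $s$ and a functional $\tilde{\mathbb E}$ such that $\tilde{\mathbb E}1=\tilde{\mathbb E}I=1$ and $\tilde{\mathbb E}p^2\ge0$ for $\deg p\le d=\lfloor\delta m\rfloor$. Here $I(z)$ is the fraction of constraints satisfied by $z$. Set $\tilde{\mathbb E}z_S=0$ for $|S|>2d$. By Cauchy–Schwarz, $|\tilde{\mathbb E}z_S|\le1$ for all $S$.

Take $\theta=2^{-28/\delta}$ and $m=\lfloor\theta n/2\rfloor$. With high probability $m\le|Y|\le3m$. For such $Y$ let $s_Y=(c-I)/(1-c)$, evaluated on the first $m$ variables of $Y$. For other $Y$ let $s_Y=0$.

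A relaxation of size $r$ gives a psd factorization of these functions of order $r$ [21, Proposition 6.1]. Proposition 6 gives $r=\Omega(2^{7m}/4^{3m})=\Omega(2^m)$. ∎

## 3. Proof of Theorem 3

### Reduction to an expander

Delete isolated vertices, leaving at most $2k/\gamma$ vertices. Delete the at most $k/4$ vertices of degree above $8/\gamma$.

While some component with more than $k/4$ vertices has expansion below $\varepsilon$, delete the edges of a cut witnessing this. Each vertex is on the smaller side at most $\log_2(16/\gamma)$ times. So for small $\varepsilon=\varepsilon(\gamma)$, at most $k/4$ edges are deleted. Some component with more than $k/4$ vertices must remain, since otherwise the treewidth would be at most $3k/4$.

We may therefore assume that $G$ has $n>k/4$ vertices and that its lazy walk $P$ has spectral gap at least $c_1=c_1(\gamma)>0$.

We will choose absolute constants $\delta$ and then $\theta$. Next we choose a large even $\ell=\ell(\gamma)$, and finally we let $n$ be large. Put
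$$\rho=\ell^{-3},\qquad \eta=(1-c_1)^{\ell/2},\qquad N=\rho n,\qquad M=\lceil2000\,n/\rho^2\rceil .$$

### A random minor

Let $U\subseteq V$ be a random set of density $\rho/\theta$, and let $Y\subseteq U$ be a random subset of density $\theta$.

Independently sample $M$ *spiders*. A spider has a uniformly random centre and three *legs*, which are independent lazy walks of length $\ell$ from the centre. Their ends are the *feet*. The positions on a leg after time $\ell/2$ are *outer*.

* A spider is *active* if its feet lie in $U$ and no outer position of a leg occupies the same vertex as any position of another leg.
* An active spider is *clean* if, whenever it shares a vertex with another active spider, both positions are outer positions of legs with the same foot.

Let $I$ be the bipartite graph joining each clean spider to its three feet. Then $I$ is a minor of $G$. For a foot $u$, take as branch set the union of the outer parts of the clean legs ending at $u$. For a clean spider, take the union of the initial segments of its legs, each stopped just before it first meets a vertex of its own outer part. These sets are connected, pairwise disjoint, and adjacent as required.

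We next bound the expected number of spiders that have all feet in $U$ but are not clean. In a stationary walk indexed by a tree, two positions at distance at least $\ell/2$ coincide with probability at most $1/n+\eta\le2\eta$. There are three contributions.

* Forbidden coincidences within one spider contribute $O(M\ell^2\eta)$.
* Intersecting pairs of active spiders with no common foot have six distinct feet in $U$. They contribute $O(M^2\ell^2n^{-1}(\rho/\theta)^6)$.
* Two specified feet of different spiders coincide with probability $1/n$. Given this, the two spiders form one tree-indexed walk, and every forbidden coincidence involves positions at distance at least $\ell/2$. Such pairs contribute $O(M^2n^{-1}\ell^2\eta)$.

The total is $O(N(\theta^{-6}/\ell+\ell^{17}\eta))$. So for large $\ell$, with probability at least $0.9$, there are at most $N$ such spiders.

### An expanding subfamily

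With high probability $N/2\le|Y|\le2N$. Condition on such a $Y$.

A spider has all its feet in a set $S$ of density $\sigma$ with probability $\mathbb E_v\big[(P^\ell1_S)(v)^3\big]$. This is at least $\sigma^3$ by Jensen's inequality. It is at most $4\sigma^3+4\eta$, because $P^\ell1_S-\sigma$ is bounded by $1$ and has mean square at most $\eta$. In particular, with high probability at least $240N$ spiders have all feet in $Y$.

Call a family of $t$ spiders *crowded* if it has at most $1.6t$ distinct feet. Take $\ell$ so large that $\eta\le\delta^3\rho^3$. For $\delta N\le t\le2\delta N$, the probability that some crowded family of $t$ spiders has all feet in $Y$ is at most
$$(4/\delta)^{1.6t}\binom Mt\big(O(\delta^3\rho^3)\big)^t\le\big(O(\delta^{0.4})\big)^t .$$
Fix $\delta<1/10$ so that this is at most $2^{-t}$. With high probability there is then no such family for any $t$ in this range.

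From the clean spiders with all feet in $Y$, remove a largest crowded family of size at most $2\delta N$. Call the rest $\mathcal F$. The removed family has size below $\delta N$, and a disjoint union of crowded families is crowded. So $\mathcal F$ has no nonempty crowded subfamily of size at most $\delta N$.

Let $\operatorname{odd}(\mathcal A)$ be the set of vertices that are feet of an odd number of members of $\mathcal A$. A family of $t$ triples covering more than $1.6t$ vertices covers more than $0.2t$ of them exactly once. Thus, with probability at least $0.8$ overall,
$$|Y|\le2N,\qquad|\mathcal F|\ge200N,\qquad|\operatorname{odd}(\mathcal A)|\ge|\mathcal A|/5\quad\text{for all }\mathcal A\subseteq\mathcal F\text{ with }|\mathcal A|\le\delta N.\tag{1}$$

### Hard inequalities

Give each leg an independent random sign. For a clean spider $\tau$ and $x\in\{\pm1\}^U$, let $a,b,c$ be the values at its feet multiplied by these signs. Put
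$$h_\tau(x)=|a+b+c+1|=2+\tfrac12(1+abc)(a+b+c-1).\tag{2}$$

For fixed $x$, the variables $h_\tau(x)$ are independent, lie in $[0,4]$, and have mean $3/2$. Assume (1). By Hoeffding's inequality, the function
$$s_Y=\tfrac74|\mathcal F|-\sum_{\tau\in\mathcal F}h_\tau$$
is nonnegative on $\{\pm1\}^Y$, except with probability $2^{2N}e^{-|\mathcal F|/128}=o(1)$.

Fix $U$, the spiders and the signs so that (1) and $s_Y\ge0$ hold with probability at least $1/2$ over $Y$. For all other $Y$, set $s_Y=0$.

Write $QP(I)$ in $\pm1$ coordinates. When $s_Y\geq 0$ as above, the inequality
$$\sum_{\tau\in\mathcal F}x_\tau(a+b+c+1)\le\tfrac74|\mathcal F|$$
is valid for $QP(I)$. Extend $x\in\{\pm1\}^U$ to all clean spiders by letting $x_\tau$ be the sign of $a+b+c+1$, with $x_\tau=1$ at zero. This extension does not depend on $Y$, and its slack in the inequality is $s_Y(x_Y)$.

We show that $s_Y$ is $d$-hard for $d=\delta N/40$, using the construction of Grigoriev [12] and Schoenebeck [26]. Let $\epsilon_\tau$ be minus the product of the three signs of $\tau$. Define
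$$\tilde{\mathbb E}\,z_{\operatorname{odd}(\mathcal A)}=\prod_{\tau\in\mathcal A}\epsilon_\tau\qquad(\mathcal A\subseteq\mathcal F,\ |\mathcal A|\le\delta N/2),$$
and let $\tilde{\mathbb E}$ vanish on all other monomials. This is well defined by (1).

Suppose $|S|,|T|\le d$ and $\tilde{\mathbb E}z_Sz_T\ne0$. By (1), the corresponding family has size at most $\delta N/4$. Hence, for sets of size at most $d$,
$$\tilde{\mathbb E}[z_Sz_T]\;\tilde{\mathbb E}[z_Tz_R]=\tilde{\mathbb E}[z_Sz_R]$$
whenever the left side is nonzero. So the matrix $(\tilde{\mathbb E}z_Sz_T)_{|S|,|T|\le d}$ is block diagonal with blocks of the form $vv^\top$, and is psd.

For $\tau\in\mathcal F$ we have $\tilde{\mathbb E}(1+abc)^2=0$. Cauchy–Schwarz and (2) give $\tilde{\mathbb E}h_\tau=2$. Thus $\tilde{\mathbb E}s_Y=-|\mathcal F|/4\le-1$.

Take $\theta=2^{-800/\delta}$. Proposition 6, with $m=2N$ and $K=2M$, gives
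$$\operatorname{xc_{psd}}(QP(G))+1\ge\operatorname{xc_{psd}}(QP(I))+1\ge\frac{2^N}{30M}=2^{\Omega_\gamma(k)}.\qquad∎$$

## 4. Wirings, and the deduction of Theorems 1 and 2

A *wiring* of a graph places on each edge $uv$ either no constraint, the equality $x_u=x_v$, or the exclusion $x_ux_v=0$. All variables are now in $\{0,1\}$.

A graph *realizes* $S\subseteq\{0,1\}^m$ at $m$ specified vertices if there are a wiring and an affine function $\lambda$ with two properties:

* $\lambda\ge0$ on all solutions of the wiring;
* $S$ is the projection to the specified vertices of the solutions with $\lambda=0$.

We say that $G$ *simulates* $H$ if there is an injection $V(H)\to V(G)$ at which $G$ realizes the solution set of every wiring of $H$.

**Lemma 7.**

1. *If $G$ simulates $H$ and $H$ realizes $S$, then $G$ realizes $S$. Simulation is transitive, and every graph simulates its minors.*
2. *Let $G_0$ and $G_1$ be edge-disjoint, with $V(G_0)\cap V(G_1)=R$. If $G_1$ simulates the complete graph $K_R$ at $R$, then $G_0\cup G_1$ simulates $G_0\cup K_R$.*
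3. *If $G$ realizes $S$, then $\operatorname{conv}S$ is a coordinate projection of a face of $X(f)$, for some $f$ on $G$ with coefficients in $\{0,\pm1\}$.*
4. *Let $q\ge0$ be a quadratic polynomial on $\{0,1\}^{V(D)}$ whose products correspond to edges of a graph $D$. Then $D$, with every edge subdivided twice, realizes $q^{-1}(0)$.*
5. *For some $g=O(s^2)$, the $g\times g$ grid simulates $K_s$ at the first $s$ vertices of its first column.*

*Proof.* (1) Use $\lambda_H+M\lambda_G$ with $M$ large. For minors, put equalities inside the branch sets.

(2) Take the union of the two wirings, and the affine function supplied by $G_1$.

(3) Let $q$ be the sum of $\frac12(x_u+x_v)-x_ux_v$ over the equalities and of $x_ux_v$ over the exclusions. For small $\varepsilon>0$, the function $q+\varepsilon\lambda$ is nonnegative on $\{0,1\}^V$. It vanishes exactly on the solutions with $\lambda=0$. It equals an affine function plus a bilinear $f$ with coefficients in $\{0,\pm1\}$, so it defines the required face of $X(f)$.

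(4) Let $u,a,b,v$ be a subdivided edge. With three exclusions, the minimum of $1-x_a-x_b$ over $x_a,x_b$ is $x_ux_v$. If the middle edge is an equality instead, the minimum of $1-x_u-x_v-x_a$ is $-x_ux_v$. Obtain $\lambda$ by replacing each product term of $q$ with a positive multiple of one of these expressions.

(5) We use crossover gadgets, as in [1]. The polynomial $(a+b+t-2w)^2$ vanishes for some $w$ exactly when $a\oplus b\oplus t=0$. Take a wheel with hub $t$ and rim $a,b,a',b'$. Impose this parity condition on the faces $abt$, $ba't$ and $b'at$, each with a new vertex $w$ inside. On the rim, the three conditions say exactly that $a'=a$ and $b'=b$.

By (4), a fixed planar graph realizes this relation, with the four terminals in this order on its outer face. This graph is a minor of a fixed square grid, with the terminals at the midpoints of the four sides.

Now spread the $s$ specified vertices into $s$ well-separated horizontal paths of equalities. For each pair $i<j$, run a separate vertical path from path $i$ to path $j$, with a gadget at every crossing. Its last edge carries the constraint for $ij$, and its other edges carry equalities. ∎

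The main structural result is the following. It is proved in Section 5.

**Theorem 8.** *There is a constant $C'$ such that every graph of sufficiently large treewidth $k$ simulates every graph with at most $k/\log^{C'}k$ vertices and edges.*

**Proof of Theorem 2.** We may assume that all gates are AND or NOT gates. Form the sum of the following nonnegative polynomials:

* $uv-2y(u+v)+3y$ for each gate $y=u\wedge v$;
* $(u+y-1)^2$ for each gate $y=\neg u$;
* $1-y$ for the output $y$.

Its zero set projects onto $S$. Apply Lemma 7(4), Theorem 8, and Lemma 7(1) and (3). ∎

**Proof of Theorem 1.** Let $H$ be a cubic expander with $h$ vertices. Its treewidth is $\Omega(h)$. The vertex set of $QP(H)$ is accepted by a circuit of size $O(h)$. By Theorem 2 we may take $h=k/\operatorname{polylog}k$ and obtain $QP(H)$ as a projection of a face of some $X(f)$. Theorem 3 gives $\operatorname{xc_{psd}}(X(f))\ge2^{\Omega(h)}$. ∎

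## 5. Proof of Theorem 8

We divide $G$ into clusters with polylogarithmic boundary. Grid minors are used only inside clusters, where their polynomial loss costs only a polylogarithmic factor. They allow a few wires to cross within each cluster. We then route the target graph so sparsely that no cluster is overloaded.

The clustering follows Chekuri and Chuzhoy [6]. Combining edge sampling with the cut-matching game is an idea of Rao and Zhou [24]. Routing along short paths by the local lemma goes back to Leighton, Rao and Srinivasan.

### 5.1 Tools

**(T1) Sparsifiers [5].** A graph of treewidth $k$ has a minor of maximum degree $3$ with $O(k^4\operatorname{polylog}k)$ vertices and treewidth at least $k/\operatorname{polylog}k$.

**(T2) Well-linked sets** (see [16]). A graph of treewidth $k$ has a set $W$ of $k$ vertices with $|\partial A|\ge\min(|W\cap A|,|W\setminus A|)$ for all $A$.

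**(T3) Rooted grids.** A *separation* is a pair $(A,B)$ of sets covering the vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. There is a constant $c$ such that the following holds for $g\ge2$.

Suppose that one side of each separation of order below $g^c$ is declared *small*, and that no three small sides cover the vertices. (This defines a tangle.) Let $1\le|S|\le g$, and suppose that $S$ lies in no small side of a separation of order below $|S|$. Then there is a $g\times g$ grid minor in which each of the first $|S|$ branch sets of the first column contains a vertex of $S$.

This is [22, Theorem 1.2]. Its proof needs only a grid of side $O(g^2)$ controlled by the tangle. Polynomial order suffices for this, by [6] in the tangle form of [18, Section 14].

**(T4) Cut-matching game [19].** On an even number $h$ of points, one can adaptively choose $O(\log^2h)$ bisections with the following property. If each is answered by a perfect matching across it, the union of the matchings is a multigraph of expansion at least $1/2$.

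**(T5) Minors in expanders [7].** There is a constant $c$ such that, for $0<\phi<1$, every $h$-vertex graph of maximum degree $D$ and expansion at least $\phi$ contains as a minor every graph with at most $(\phi/D)^ch/(c\log h)$ vertices and edges.

**(T6) Cut counting [17].** A connected $n$-vertex multigraph has $n^{O(j)}$ cuts of size at most $j$ times the minimum.

**(T7) Chernoff bound.** A sum of independent variables in $[0,b]$ with mean at most $R/6$ is at least $R$ with probability at most $2^{-R/b}$.

**(T8) Local lemma.** Let finitely many events be determined by independent variables. Give an event $\mathcal E$ that depends on $j$ variables the weight $2^j\Pr[\mathcal E]$. Suppose that, for each variable, the events depending on it have total weight at most $1/2$. Then all the events can be avoided. This is the general Lovász local lemma with the weights as parameters.

By (T1), we may assume that $G$ is connected, has maximum degree $3$, and has at most $k^5$ vertices. Take $W$ from (T2). Put $\Lambda=\lceil\log_2k\rceil$ and
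$$\alpha=\frac1{10\Lambda},\quad\ell=\Lambda^5,\quad s=\Lambda^{17},\quad L=\Lambda^{c_0},\quad T=\Lambda^{20}L,\quad p=\frac{\Lambda^2}T .$$
Here $c_0$ is a large integer constant, fixed in Lemma 9. Throughout, $k$ is large.

### 5.2 Clusters

For $A\subseteq C\subseteq V$, let $t_C(A)$ be the number of edges of $\partial C$ with an end in $A$. Call $C$ *linked* if every partition $C=A\cup B$ has at least $\alpha\min(t_C(A),t_C(B))$ edges between $A$ and $B$. Since $G$ is connected, linked sets induce connected subgraphs.

Consider partitions of $V$ into linked sets $C$ with $|\partial C|\le T$ and $|W\cap C|\le k/2$. The partition into singletons is one. Choose such a partition with the fewest edges between its sets, and call its sets *clusters*.

Each edge between clusters has two *half-edges*, one at each end. The half-edges at a cluster form its *zone*, which has size at most $T$.

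**Claim.** *Let $A$ be a union of clusters with $|\partial A|\le T$ and $|W\cap A|\le k/2$. Then $A$ carries at most $2|\partial A|$ half-edges.*

*Proof.* Starting from the single set $A$, repeatedly split any set that is not linked along a violating partition. Suppose a set with boundary size $t=a+b$, where $a\le b$, is split along $e<\alpha a$ edges. The parts have boundary sizes $a+e\le2t/3$ and $b+e\le t$. So all boundary sizes stay at most $T$, and the sum of $t\ln t$ over all sets drops by at least
$$a\ln(3/2)-2e\ln t\ge2e\Lambda .$$
This sum starts at no more than $|\partial A|\Lambda$, so at most $|\partial A|/2$ edges are cut in total.

The resulting sets could replace the clusters in $A$. By minimality, at most $|\partial A|/2$ edges join distinct clusters in $A$. ∎

Define an auxiliary graph $J$ whose vertices are the half-edges. Join the two halves of each edge by a *real* edge. On each zone, place a graph of *virtual* edges with expansion at least $1$ and degree bounded by an absolute constant.

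By (T2), every cluster satisfies $|W\cap C|\le|\partial C|$. Choose $|W\cap C|$ half-edges in its zone and call them *terminals*. The set $W'$ of terminals has size $k$. For every $A\subseteq V(J)$, with complement $\bar A$, we claim that
$$|\partial_JA|\ge\tfrac13\min(T,|A|,|\bar A|),\qquad|\partial_JA|\ge\tfrac12\min(|W'\cap A|,|W'\cap\bar A|).\tag{3}$$

To see this, let $A^*$ be the union of the zones that lie more than half in $A$. Then $|A\triangle A^*|$ is at most the number of virtual edges in $\partial_JA$. The real edges form a matching, so $|\partial_JA^*|\le|\partial_JA|$. The first inequality now follows from the Claim, applied to the clusters of $A^*$ or of its complement. The second follows from (T2).

### 5.3 Crossing inside clusters

Divide each cluster $C$ into connected *parts*. If $|\partial C|<L$, the only part is $C$. Otherwise each part carries between $L$ and $4L$ half-edges.

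To obtain such parts, root a spanning tree at a leaf. Repeatedly cut off a lowest subtree carrying at least $L$ half-edges. Such a subtree carries at most $3L$. Merge the final remainder into an adjacent part.

The half-edges of one part form a *group*.

**Lemma 9.** *Let $F$ be a subgraph of $J$ with at most $s$ vertices in each zone. Let $F^*$ be obtained from $F$ by identifying vertices in the same group. Then $G$ simulates $F^*$.*

*Proof.* Delete the edges between clusters that do not correspond to real edges of $F$. Delete the clusters whose zones miss $F$. Contract each cluster with $|\partial C|<L$ to a vertex.

Let $C$ be any other cluster, and write $t=t_C$. Let $U\subseteq C$ be the set of vertices that carry half-edges of $F$, so $1\le|U|\le s$. Since $C$ is linked and degrees are at most $3$, every separation $(A,B)$ of $G[C]$ of order $j$ satisfies
$$\min(t(A),t(B))\le3j/\alpha+3j\le6j/\alpha.\tag{4}$$

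Choose a separation $(A,B)$ of minimum order subject to $U\subseteq A$ and $t(A)<L/10$. The separation $(U,C)$ qualifies, and $G[C]$ is connected. So $S=A\cap B$ satisfies $1\le|S|\le s$.

Let $(A',B')$ be a separation of $G[B]$ of order below $\alpha L/60-s$. Applying (4) to $(A\cup A',B'\cup S)$ shows that $t(A')<L/10$ or $t(B')<L/10$. Declare that side small. Since $t(B)>9L/10$, no three small sides cover $B$.

Suppose that $S\subseteq A'$, that $A'$ is small, and that $(A',B')$ has order below $|S|$. Then $(A\cup A',B')$ is a separation of $G[C]$ of the same order, and $t(B')>8L/10$. By (4), $t(A\cup A')<L/10$. This contradicts the choice of $(A,B)$.

For large $c_0$, (T3) therefore gives a grid minor in $G[B]$, rooted at $S$, of the side $g=O(s^2)$ required in Lemma 7(5).

Each part $D$ of $C$ is connected and has $t(D)\ge L>t(A)$. Hence every component of $G[D\cap A]$ meets $S$. Partition $D\cap A$ into connected sets, each containing exactly one vertex of $S$. Add each set to the branch set of that vertex. Now each vertex of $U$ lies in the branch set of a root belonging to its own part.

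Pass to this minor. By Lemma 7(2) and (5), we may replace the grid by a complete graph on its roots. Then contract roots that belong to the same part. Doing this in every cluster gives a graph that is simulated by $G$ and contains $F^*$. ∎

It remains to find a subgraph $F$ as in Lemma 9 such that $F^*$ contains the target graph as a minor.

### 5.4 Cores, links and footprints

Put $\phi=1/(24\log_2|V(J)|)$. Choose a maximal family of disjoint sets $K\subseteq V(J)$ such that $|K|\ge T$ and $J[K]$ has expansion at least $\phi$. Call these sets *cores*.

Every set $A$ disjoint from the cores has $|\partial_JA|\ge|A|/4$. Indeed, split $J[A]$ along sparse cuts until every piece has expansion at least $\phi$ or is a single vertex. Charging each cut to its smaller side shows that at most $|A|/24$ edges are cut. By maximality, every piece has fewer than $T$ vertices. Since $|V(J)|\ge2T$, summing (3) over the pieces gives $|A|/3\le|\partial_JA|+|A|/12$.

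By the Dirichlet form of Cheeger's inequality, the lazy walk on $J$ killed at the cores has operator norm $1-\Omega(1)$. Start an independent walk of length $\Theta(\Lambda)$ at every vertex. With high probability all of them reach a core. The transition matrix is doubly stochastic, so by (T7), with high probability every vertex is visited by $O(\Lambda)$ walks.

We may thus fix a walk $Q_v$ of length $O(\Lambda)$ from each vertex $v$ to a core vertex $\pi(v)$, such that each vertex lies on $O(\Lambda)$ of these walks. If $v$ is in a core, then $\pi(v)=v$.

Each edge $uv$ of $J$ gives a *link*: the walk from $\pi(u)$ to $\pi(v)$ formed by $Q_u$, $uv$ and $Q_v$. Let $\Gamma$ be the multigraph whose vertices are the cores and whose edges are the links. Place each terminal $w$ at the core containing $\pi(w)$. By (3), every cut of $\Gamma$, of size $b$ say, satisfies
$$b\ge T/3,\quad\text{and one of its sides holds at most }2b\text{ terminals.}\tag{5}$$

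Let $P_K$ be the lazy walk on $J[K]$. Choose $\ell_0=O(\Lambda^3)$ so that every entry of $P_K^{\ell_0}$ is at least $1/(2|K|)$, for every core $K$. A *bridge* from $u$ to $v$ in $K$ is this walk, run for $\ell_0$ steps from $u$ and conditioned to end at $v$.

If $v$ is uniform in $K$, the bridge visits $w$ with probability at most
$$\kappa(u,w)=2\sum_{t=0}^{\ell_0}P_K^t(u,w).$$
Set $\kappa(u,w)=0$ unless $u$ and $w$ share a core. The matrix $\kappa$ is symmetric and has row sums $O(\Lambda^3)$.

An *item* is a link or a terminal. Each item $i$ has a *footprint* $\varphi_i$, which is a measure on $V(J)$.

* For a link with ends $u,u'$, put $\varphi_i(w)=1[w\text{ is on the link}]+\kappa(u,w)+\kappa(u',w)$.
* For a terminal at $K$, put $\varphi_i(w)=|K|^{-1}\sum_{u\in K}\kappa(u,w)$.

Each vertex lies on $O(\Lambda)$ links, and each core $K$ holds $O(\Lambda|K|)$ terminals. Therefore
$$\varphi_i(V(J))\le\ell,\qquad\sum_i\varphi_i(w)\le\ell,\qquad\varphi_i(w)\le\ell/T\ \text{ if $i$ is a terminal}.\tag{6}$$

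Define the *interference* of two items by $a_{ij}=\sum_B\varphi_i(B)\varphi_j(B)$, where $B$ runs over the groups. By (6), $\sum_ja_{ij}\le4L\ell^2$.

Say that distinct items *conflict* if $a_{ij}>\Lambda^{-3}$. An item conflicts with at most $\Delta=4L\Lambda^{13}$ others. If $i$ is a terminal, then $a_{ij}\le4L\ell^2/T\le\Lambda^{-3}$ for every $j$, including $j=i$. In particular, terminals have no conflicts.

### 5.5 Sampling

**Lemma 10.** *One can select a set of items, and colour the selected links with $\Lambda^3$ colours, so that the following hold.*

* *(a) At least $pk/100$ terminals are selected.*
* *(b) Every cut of $\Gamma$ of size $b$ contains at least $pb/4$ selected links of each colour. One of its sides holds at most $pb/4$ selected terminals.*
* *(c) For each selected item $i$, the sum of $a_{ij}$ over selected $j\ne i$ is at most $1/\Lambda$.*
* *(d) For each zone $Z$, the sum of $\varphi_i(Z)$ over selected $i$ is at most $6\Lambda^{10}$.*

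*Proof.* Sample items independently. A terminal is sampled with probability $p/48$. A link is sampled with probability $q=\Lambda^3p$ and gets a uniformly random colour.

Order the links. Call a link *blocked* if it conflicts with an earlier sampled link. Select all sampled terminals and all sampled links that are not blocked. We show that each property holds with high probability.

Property (a) follows from the Chernoff bound.

For (c), fix $i$ and sum $a_{ij}$ over the sampled $j\ne i$ that do not conflict with $i$. The terms are at most $\Lambda^{-3}$, and the mean is at most $4qL\ell^2=4\Lambda^{-5}$. By (T7), the sum exceeds $1/\Lambda$ with probability at most $2^{-\Lambda^2}$.

For (d), the terms are at most $\ell$ and the mean is at most $q\ell T=\Lambda^{10}$. So the failure probability is at most $2^{-\Lambda^5}$. There are $k^{O(1)}$ items and zones, so union bounds give (c) and (d).

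For (b), fix a cut of size $b$. Charge each blocked link in the cut to the sampled links it conflicts with. This bounds the number of blocked links in the cut by a sum of independent variables in $[0,\Delta]$, with mean at most $q\Delta b=4b/\Lambda^2$. So at least $b/2$ of its links are blocked with probability at most $2^{-b/(2\Delta)}\le2^{-pb}$.

Whether a link is blocked depends only on earlier links. Hence the first $\lceil b/2\rceil$ unblocked links of the cut receive fresh independent trials; we pad with dummy trials if there are fewer. A given colour occurs fewer than $pb/4$ times in these trials with probability at most $e^{-pb/16}$.

By (5) and (T7), the side with at most $2b$ terminals holds more than $pb/4$ sampled terminals with probability at most $2^{-pb/4}$.

Finally, $pb\ge\Lambda^2/3$ for a minimum cut. By (T6), the sum of these failure probabilities over all cuts and colours is at most $\sum_{j\ge1}k^{O(j)}e^{-\Omega(j\Lambda^2)}=o(1)$. ∎

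Discard a terminal if necessary, so that the number $h\ge k/T$ of selected terminals is even. Take any bisection of these terminals and any colour. By (b) and the max-flow min-cut theorem, the two halves can be matched by edge-disjoint paths of that colour in $\Gamma$. Paths of length zero are allowed.

Play the game (T4), using a new colour in every round. This produces an expander on the selected terminals whose edges are represented by edge-disjoint paths in $\Gamma$. Its underlying simple graph has degree at most $\Lambda^3$ and expansion at least $1/(2\Lambda^3)$. By (T5), it contains as a minor every graph with at most $k/\Lambda^{O(1)}$ vertices and edges.

Let $H$ be the target graph. Every graph is a minor of a graph of linear size with all degrees between $1$ and $3$, so we may assume that $H$ has this form. The expander then contains a subdivision of $H$. This gives the following data.

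* Each vertex $v$ of $H$ has its own selected terminal, located at some core $K(v)$.
* Each edge $uv$ of $H$ has a walk of selected links from $K(u)$ to $K(v)$.
* No link is used twice in total.

### 5.6 The embedding

If the walk for an edge $uv$ has $t$ links, subdivide $uv$ into $t+3$ edges. Assign the links, in order, to the first $t$ of them. Assign the terminal of $v$ to the last three. Call the resulting graph $\hat H$.

Each vertex $x$ of $\hat H$ has a core $K(x)$, found by following the walk and then staying at $K(v)$. Each edge $\sigma$ of $\hat H$ has an item, whose footprint we denote by $\varphi_\sigma$. A link is assigned to at most one edge, and a terminal to at most nine.

Choose $\xi_x\in K(x)$ uniformly and independently. For each edge $\sigma=xy$, use a further independent random seed to form a walk $R_\sigma$ in $J$ from $\xi_x$ to $\xi_y$.

* If the item of $\sigma$ is a terminal, $R_\sigma$ is a bridge.
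* If it is a link, $R_\sigma$ consists of a bridge, the link, and another bridge.

Each $R_\sigma$ has at most $\ell$ vertices and depends on three independent variables. It visits $w$ with probability at most $\varphi_\sigma(w)$. The walks of pairwise disjoint edges are independent.

Put $m=\Lambda^{11}$. We define two kinds of bad events.

1. For two disjoint edges $\sigma,\sigma'$: the walks $R_\sigma$ and $R_{\sigma'}$ meet a common group.
2. For a zone $Z$ and $m$ pairwise disjoint edges: all $m$ walks meet $Z$.

Fix an edge $\sigma$. The probability of an event of the first kind is at most the interference of the two items. By (c), those involving $\sigma$ have total probability at most $9/\Lambda+9\Lambda^{-3}$. Their total weight is thus $O(1/\Lambda)$.

By (d) and (6), the events of the second kind involving $\sigma$ have total weight at most
$$8^m\sum_Z\varphi_\sigma(Z)\,\frac{(54\Lambda^{10})^{m-1}}{(m-1)!}\le8\ell\left(\frac{432e\Lambda^{10}}{m-1}\right)^{m-1}=o(1).$$
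Each variable affects at most three edges. By (T8), all bad events can be avoided.

Fix such an outcome, and let $F$ be the union of the walks. The edges of $\hat H$ whose walks meet a given zone contain no matching of size $m$. Since $\hat H$ has maximum degree $3$, there are fewer than $5m$ of them. So $F$ has at most $5m\ell\le s$ vertices in each zone. By Lemma 9, $G$ simulates $F^*$.

In $F^*$, the walks of adjacent edges of $\hat H$ intersect, and the walks of disjoint edges are disjoint. For $v\in V(H)$, let $B_v$ be the union of the walks of the edges at $v$. These sets are connected. They are pairwise disjoint because each edge of $H$ was subdivided into at least three edges.

For an edge $uv$ of $H$, consider the union of the walks of its interior subdivision edges. This union is connected and meets both $B_u$ and $B_v$. It avoids all other sets $B_w$, and the corresponding unions for all other edges of $H$. A shortest path within it from $B_u$ to $B_v$ represents $uv$.

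Hence $H$ is a minor of $F^*$, and $G$ simulates $H$. This proves Theorem 8. ∎
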